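\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\pp}{{\cal P}}
\newcommand{\dg}{{\cal D}(\pp,w)}
\newcommand{\cc}{{\cal C}}
\newcommand{\tr}{{\cal T}}
\newcommand{\uu}{{\cal U}}
\newcommand{\vv}{{\cal V}}
\newcommand{\ww}{{\cal W}}
\newcommand{\aaa}{{\cal A}}
\newcommand{\gr}{{\cal G}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wY}{\widehat Y}
\newcommand{\supp}{\mathop{\rm supp}}
\newenvironment{pf}[1][Proof]{\par\medskip{\bf #1.}\ \ }{\hfill$\Box$\par\medskip}

\newtheorem{thm}{\quad Theorem}
\newtheorem{lm}[thm]{\quad Lemma}
\newtheorem{cy}[thm]{\quad Corollary}
\newtheorem{rk}[thm]{\quad Remark}

\begin{document}

\title{Rigidity and a Tits alternative for diagram groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guba and Sapir proved that if a diagram group contains R.\,Thompson's group
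$F$, then the underlying semigroup contains an idempotent. We show that the
same conclusion follows from the presence of any subgroup that is not
elementary amenable and has no non-abelian free subgroups. In fact, every
subgroup of a diagram group is elementary amenable, or contains $F$, or
contains a non-abelian free group. In particular, the Brin--Sapir conjecture
holds for subgroups of $F$. We also prove that every countable subgroup of a
diagram group without non-abelian free subgroups embeds into $F$.
\end{abstract}

\section{Introduction}

Diagram groups go back to Meakin and Sapir. Their basic theory is due to
Kilibarda~\cite{Kil} and to Guba and Sapir~\cite{GS97,GS99,GS06a}, and their
actions on CAT(0) cube complexes were found by Farley~\cite{Far}. The class
includes free groups, iterated wreath products of infinite cyclic groups, and
R.\,Thompson's group $F$.

Let us recall the definition. Take a semigroup presentation
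$\pp=\langle\,\Sigma\mid{\cal R}\,\rangle$ and a word $w\in\Sigma^+$. A
derivation of $w$ from itself can be drawn as a plane diagram, with one cell
for each application of a relation. Such diagrams are multiplied by placing one
under the other and cancelling adjacent pairs of mutually inverse cells. This
gives the {\em diagram group} $\dg$. For
$\pp=\langle\,x\mid x^2=x\,\rangle$ one obtains $F$, the group of increasing
piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all
dyadic, and with slopes integer powers of $2$.

The rigidity theorem of Guba and Sapir~\cite{GS02} says that $\dg$ contains a
copy of $F$ if and only if $w$ is divisible, modulo $\pp$, by an idempotent.
Its proof depends on the defining relations of $F$. We shall see that two much
weaker properties of $F$ already force the idempotent: $F$ has no non-abelian
free subgroups~\cite{BS}, and it is not elementary amenable~\cite{CFP}. The
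{\em elementary amenable} groups form the least class that contains the finite
and the abelian groups and is closed under subgroups, quotients, extensions and
directed unions.

\begin{thm}
\label{rigid}
For every semigroup presentation $\pp$ and every word $w\in\Sigma^+$, the
following are equivalent.
\begin{enumerate}
\item The group $\dg$ has a subgroup that is not elementary amenable and has no
non-abelian free subgroups.
\item The group $\dg$ contains a copy of $F$.
\item There are words $w_1,w_2\in\Sigma^*$ and $e\in\Sigma^+$ with
$w=w_1ew_2$ and $e^2=e$ modulo $\pp$.
\end{enumerate}
\end{thm}

The equivalence $2\Longleftrightarrow3$ is the theorem of~\cite{GS02}. The new
implication is $1\Longrightarrow2$. In the topological language of~\cite{GS02},
it says that if a directed 2-complex admits no directed morphism from the Dunce
hat, then each subgroup of each of its diagram groups is elementary amenable or
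contains a non-abelian free group.

The copy of $F$ can even be found inside the subgroup from condition 1.

\begin{thm}
\label{tits}
A subgroup of a diagram group is elementary amenable if and only if it contains
neither a copy of $F$ nor a non-abelian free group.
\end{thm}

Theorem~\ref{tits} is a combination of the next two results. We call them the
dichotomy theorem and the embedding theorem.

\begin{thm}
\label{dich}
Every subgroup of $F$ is elementary amenable or contains a copy of $F$.
\end{thm}

\begin{thm}
\label{emb}
Every countable subgroup of a diagram group that has no non-abelian free
subgroups embeds into $F$.
\end{thm}

Theorem~\ref{dich} is the conjecture of Brin and Sapir~\cite{Br05,Sap} for
subgroups of $F$; see also \cite[Conjecture 1]{BBM}. The closest earlier results
are Brin's ubiquity theorem~\cite{Br99}, which we use to produce the copy of
$F$, Bleak's description of the solvable subgroups~\cite{Bl}, and the work of
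Bleak, Brin and Moore~\cite{BBM}. The last of these shows that the elementary
amenable side of the dichotomy is large: $F$ has finitely generated elementary
amenable subgroups of class $\alpha+2$ for every ordinal $\alpha<\ve_0$.

Theorem~\ref{emb} answers, for countable groups, a question of Guba and Sapir
\cite[Problem 6.5]{GS06b}, which is raised again in the survey~\cite{Gen22}. It
was known that such a group is an extension of an abelian group by a subgroup
of $F$ \cite{GS06b,Gen17}.

It has recently been proved that $F$ is not amenable; see~\cite{OAI} and the
exposition~\cite{KL}. None of our theorems depends on that result. Together
with Theorem~\ref{tits}, it describes all amenable subgroups of diagram groups.

\begin{cy}
Every amenable subgroup of a diagram group, and in particular of $F$, is
elementary amenable.
\end{cy}

The main step is a statement about arbitrary finitely generated subgroups of
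$F$, which we call the stabilization theorem. For $G\le F$ and $c\in[0,1)$, let
$G(c)$ be the subgroup of all elements of $G$ that are identical on some right
neighbourhood of $c$.

\begin{thm}
\label{stab}
Let $G$ be a finitely generated subgroup of $F$, and let $c_0\le c_1\le\cdots$
be points of $[0,1)$ with $G(c_0)\ge G(c_1)\ge\cdots$. Let
$L_0\ge L_1\ge\cdots$ be finitely generated groups with $L_m\le G(c_m)$ for all
$m$. Then some $L_n$ is contained in all the groups $G(c_m)$.
\end{thm}

We prove it in Section~\ref{s2}. In Section~\ref{s3} we show that a
counterexample to Theorem~\ref{dich} would contradict it. Section~\ref{s4}
passes from $F$ to all diagram groups.

\section{Proof of the stabilization theorem}
\label{s2}

Groups act on the right, and $g^h=h^{-1}gh$. Let $\cc$ be the set of infinite
binary sequences, ordered lexicographically. A finite binary word $u$
determines the closed {\em standard interval} $[u]$, which consists of the
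numbers having a binary expansion that begins with $u$. We call $u\to v$ a
{\em branch pair} of $g\in F$ if $g$ maps $[u]$ linearly onto $[v]$. The
formula
$$
(uy,k)g=(vy,\,k+|u|-|v|),\qquad y\in\cc,\ k\in\zz,
$$
where $u\to v$ is a branch pair of $g$, defines an action of $F$ on
$\cc\times\zz$. On the first coordinate this is the usual order preserving
action of $F$ on $\cc$.

For a finite set $S\subset F$, let $\Gamma(S)$ be the graph with vertex set
$\cc\times\zz$ and with an edge $(\xi,s)$, labelled by $s$, from $\xi$ to
$\xi s$ for each vertex $\xi$ and each $s\in S$. Paths may traverse edges in
either direction.

We begin by showing that the components of this graph are close to trees.
Hyde, Skipper and Zaremsky~\cite{HSZ} proved that the orbit graphs of finitely
generated subgroups of Thompson's group $V$ are quasi-isometric to trees. We
need trees given by a local rule. The rule comes from a standard completion
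procedure for prefix rewriting, and it plays the same role as the Stallings
2-core of Guba and Sapir (see~\cite{GoS}).

\begin{lm}
\label{forest}
Let $G\le F$ be finitely generated. There are a finite generating set $S$ of
$G$, integers $R,q\ge1$, and a set of edges of $\Gamma(S)$, called special, with
the following properties.
\begin{enumerate}
\item[(a)] At most one special edge starts at each vertex, and the special edges
form a spanning tree in each component of $\Gamma(S)$.
\item[(b)] The ends of any edge are joined by a path of at most $R$ special
edges.
\item[(c)] Whether the edge $((x,k),s)$ is special depends only on $s$ and on
the first $q$ letters of $x$.
\end{enumerate}
In addition, the following holds.
\begin{enumerate}
\item[(d)] There is a finite set of standard intervals such that every standard
interval containing infinitely many points of one $G$-orbit is mapped onto a
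member of this set by an element of $G$.
\end{enumerate}
\end{lm}

\begin{pf}
Take a finite generating set $S_0$ of $G$. For each generator, list finitely
many branch pairs $u\to v$ whose intervals $[u]$ subdivide $[0,1]$. Let
$\approx$ be the right congruence on binary words generated by all these pairs.
If $u\approx v$, then $u\to v$ is a branch pair of some element of $G$.

Order words first by length and then lexicographically. The congruence is
generated by a finite set of {\em rules} $(\ell,r)$ with $\ell>r$. If there are
two different rules $(\ell,r)$ and $(\ell u,r')$, replace the second one by the
rule formed by the words $ru$ and $r'$, or delete it if these words are equal.
The congruence does not change, and both words are smaller than $\ell u$. So the
process terminates, and we may assume that the left side of a rule is never a
prefix of the left side of another rule.

For each rule $(\ell,r)$ choose $s_\ell\in G$ with branch pair $\ell\to r$. Let
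$S$ consist of $S_0$ and these elements. Declare special the edges
$((\ell y,k),s_\ell)$. Then (c) holds, and at most one special edge starts at
each vertex. Thus any cycle of special edges is a directed cycle. But along a
special edge either the second coordinate increases, or it is unchanged and the
first coordinate decreases. Hence there are no such cycles.

If $u\to v$ is a listed branch pair of $s\in S_0$, then a fixed finite chain of
rules and their inverses transforms $u$ into $v$. For all $y$ and $k$, this
chain gives a path of special edges between $(uy,k)$ and $(uy,k)s$. Each
$s_\ell$ is a word in $S_0^{\pm1}$. This proves (b) and completes the proof of
(a).

Let $[u]$ be an interval as in (d). Applying the rules, we find $v\approx u$
such that no left side is a prefix of $v$. Suppose that $v$ is not a prefix of a
left side either. Then no special edge starts at a vertex of the form $(vy,k)$.
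By (a), a component has at most one vertex at which no special edge starts. So
the sequences $vy$ lie in pairwise different $G$-orbits, and the interior of
$[v]$ contains at most one point of each orbit. This is impossible, since an
element of $G$ maps $[u]$ onto $[v]$. Thus $v$ is one of the finitely many
prefixes of the left sides.
\end{pf}

For the rest of the section, fix $G$ and $c_0,c_1,\ldots$ as in
Theorem~\ref{stab}, and $S$, $R$, $q$ as in Lemma~\ref{forest}. The word
{\em distance} refers to $\Gamma(S)$, and {\em tree distance} refers to the
spanning trees. The tree distance is at least the distance and at most $R$
times the distance.

Let $x_m$ be the binary expansion of $c_m$ with infinitely many zeros. Put
$o_m=(x_m,0)$, and let $\Omega_m$ be the component of $\Gamma(S)$ containing
$o_m$. The stabilizer of $o_m$ in $G$ is $G(c_m)$. Hence, for $m\ge n$, the
formula $o_mg\mapsto o_ng$ defines a label preserving covering
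$p_n\colon\Omega_m\to\Omega_n$. It need not take special edges to special edges.
A {\em thread} is a sequence of vertices $z_m\in\Omega_m$ with
$p_m(z_{m+1})=z_m$ for all $m$. We use the same word for compatible sequences
in other inverse systems.

A {\em tower} is a sequence $Y=(Y_m)$ of nonempty finite connected subgraphs
$Y_m\subseteq\Omega_m$ with $p_m(Y_{m+1})\subseteq Y_m$. If such a sequence is
given only from some level on, we complete it by taking images. The threads of
$Y$ are the threads with $z_m\in Y_m$ for all $m$. By K\"onig's lemma there is
at least one. We call $Y$ {\em thin} if it has finitely many threads, and
{\em thick} otherwise. The number of vertices of $Y_m$ tends to infinity if $Y$
is thick. Our aim is to show that all towers are thin.

\begin{lm}
\label{lift}
{\rm(a)} Let $Q,Q'$ be subgraphs of $\Omega_m$ with a common vertex, and let
$n\le m$. Suppose that $Q$ is connected and that $p_n$ maps $Q'$ isomorphically
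onto a graph containing $p_n(Q)$. Then $Q\subseteq Q'$.

{\rm(b)} If a tower $Y$ is thin, then $p_m\colon Y_{m+1}\to Y_m$ is an
isomorphism for all large $m$.
\end{lm}

\begin{pf}
(a) Let $e$ be an edge of $Q$ at a vertex $v$ of $Q'$. The edge $p_n(e)$ lifts
to an edge of $Q'$ at $v$. This lift is $e$, because $p_n$ is a covering. Now
use that $Q$ is connected.

(b) For fixed $m$, the graphs $p_m(Y_k)$ decrease with $k$. Let $Y'_m$ be their
eventual value. Then $p_m(Y'_{m+1})=Y'_m$, so every vertex of $Y'_m$ lies on a
thread of $Y$. Hence there is $n$ such that $p_n\colon Y'_m\to Y'_n$ is
bijective on vertices for all $m\ge n$. It is then an isomorphism, since an edge
is determined by its initial vertex and its label. For large $m$ we have
$p_n(Y_m)=Y'_n$, and (a) gives $Y_m=Y'_m$.
\end{pf}

The inequalities $c_m\le c_{m+1}$ are used only in the next lemma. This use of
the order of the interval was suggested by the oscillation of pairs of
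functions studied in~\cite{BBM}.

\begin{lm}
\label{local}
Let $(z_m)$ be a thread and let $Y$ be a tower. Fix $s\in S$ and words $u,v$ in
$S^{\pm1}$. Each of the following statements is either true for all large $m$
or false for all large $m$:
\begin{enumerate}
\item[(a)] $z_mu=z_mv$;
\item[(b)] the vertex $z_mu$ belongs to $Y_m$;
\item[(c)] the edge $(z_mu,s)$ belongs to $Y_m$;
\item[(d)] the edge $(z_mu,s)$ is special.
\end{enumerate}
\end{lm}

\begin{pf}
If one of (a)--(c) holds for $m+1$, then it holds for $m$. For (d), write
$z_{m+1}u=o_{m+1}g$. Then $z_mu=o_mg$, and $x_mg\le x_{m+1}g$. So the first
coordinates of the vertices $z_mu$ form a non-decreasing sequence in $\cc$.
Their prefixes of length $q$ are eventually constant, and
Lemma~\ref{forest}(c) applies.
\end{pf}

Given a tower $Y$, let $\wY_m$ be the union of all paths of length at most $R$
that start in $Y_m$. These graphs form a tower $\wY$ containing $Y$. The
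{\em hull} of $Y_m$ is the least subtree of the spanning tree of $\Omega_m$ that
contains all vertices of $Y_m$. It consists of these vertices and of the tree
geodesics joining the ends of edges of $Y_m$. Therefore it lies in $\wY_m$. Put
$$
K=R(R+1)(2R+1),\qquad D=8K.
$$

The following lemma is the key one. Its proof uses a dual tree, as in
Dunwoody's method of tracks~\cite{Dun}, and a minimal bad sequence argument in
the manner of Nash-Williams~\cite{NW}.

\begin{lm}
\label{squeeze}
Let $Y$ be a thick tower and let $n\ge0$. There is a thick tower $Z$ such that
$Z_m\subseteq\wY_m$ for all $m$, and any two vertices of $Z_n$ are at distance
at most $D$.
\end{lm}

\begin{pf}
Define the {\em depth} of a vertex of $\Omega_n$ as its tree distance from
$o_n$. Let $A$ and $B$ be the subgraphs of $\Omega_n$ induced on the vertices
whose depths belong to
$$
\bigcup_{i\in\zz}[4Ki,\,4Ki+3K]\qquad\mbox{and}\qquad
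\bigcup_{i\in\zz}[4Ki+2K,\,4Ki+5K],
$$
respectively. Along a path of length at most $(R+1)(2R+1)$ the depth varies by
at most $K$. So every such path lies in $A$ or in $B$.

Since $K>R$, the depths of the vertices of a connected subgraph of $A$ or of $B$
lie in a single interval $[t,t+3K]$. In the spanning tree rooted at $o_n$,
adjacent vertices of this subgraph have the same ancestor of depth
$\max(t-R,0)$. So all its vertices have the same such ancestor, and they are at
distance at most $2(3K+R)\le D$ from each other. It therefore suffices to
derive a contradiction from the following assumption.
\begin{quote}
$(*)$\ \ Every tower $Z$ contained in $\wY$ with $Z_n\subseteq A$ or
$Z_n\subseteq B$ is thin.
\end{quote}
Below we consider only levels $m\ge n$. Let $T_m$ be the hull of $Y_m$, and put
$$
A_m=\wY_m\cap p_n^{-1}(A),\qquad B_m=\wY_m\cap p_n^{-1}(B).
$$
Then $\wY_m=A_m\cup B_m$.
\medskip

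{\bf Step 1. The dual trees.}\ \ Define a bipartite graph $\tr_m$ as follows.
Its {\em $A$-vertices} are the components of $A_m$, and its {\em $B$-vertices}
are the components of $B_m$. Its edges are the components of $A_m\cap B_m$.
Each edge joins the $A$-vertex and the $B$-vertex that contain it. We claim
that $\tr_m$ is a tree.

Join each vertex of $\wY_m$ to $T_m$ by a path of length at most $R$ in
$\wY_m$. An edge of $\wY_m$, together with the paths chosen for its ends, forms
a path of length at most $2R+1$ with ends in $T_m$. Close it up by a geodesic of
$T_m$. The resulting closed path has length at most $(R+1)(2R+1)$, so it lies in
$A_m$ or in $B_m$. Since $T_m$ is a tree, these closed paths generate
$H_1(\wY_m;\zz)$. The Mayer--Vietoris sequence now gives an exact sequence
$$
0\to H_0(A_m\cap B_m)\to H_0(A_m)\oplus H_0(B_m)\to\zz\to0.
$$
This is the augmented chain complex of $\tr_m$, which proves the claim.

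The coverings induce graph maps $\tr_{m+1}\to\tr_m$. They take $A$-vertices to
$A$-vertices and $B$-vertices to $B$-vertices.
\medskip

{\bf Step 2. Directions of edges.}\ \ By Lemma~\ref{forest}(a), the finite tree
$T_m$ has exactly one vertex $r_m$ at which no edge of $T_m$ starts, and a
directed path in $T_m$ leads from any vertex to $r_m$. As the root of $\tr_m$
take the $A$-vertex containing $r_m$ if there is one, and the $B$-vertex
containing $r_m$ otherwise. Direct all edges of $\tr_m$ towards the root. An
edge has {\em type $A$} if it points to its $A$-vertex, and {\em type $B$}
otherwise.

The type of an edge $C$ of $\tr_m$ can be read from any path in $\wY_m$ that
leads from $C$ to $r_m$. If $r_m\in C$, then the type is $A$. Otherwise, let
$e$ be the edge of the path that follows its last visit to $C$. It belongs to
exactly one of $A_m$, $B_m$, and so to exactly one of the two ends of $C$ in
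$\tr_m$. The rest of the path shows that this end is joined to the root in
$\tr_m$ without using $C$. Thus $C$ has type $A$ if and only if
$p_n(e)$ belongs to $A$.

We claim that {\em along every thread $(C_m)$ of edges of the trees $\tr_m$, the
type is eventually constant}. The graphs $C_m$ form a tower, which is thin by
$(*)$. By Lemma~\ref{lift}(b), their diameters are bounded by some $d$. Choose a
thread $z_m\in C_m$. There is a word $u$ of length at most $R$ such that
$z_mu\in Y_m$ for infinitely many $m$, and hence for all $m$. Let $\gamma_m$ be
the path from $z_m$ labelled by $u$, followed by the directed path in $T_m$ from
$z_mu$ to $r_m$. It lies in $\wY_m$. Every vertex of $C_m$ is at tree distance
at most $R(d+R)$ from $z_mu$. So $\gamma_m$ does not visit $C_m$ after time
$t=R+R(d+R)$.

An edge belongs to $T_m$ if and only if it lies on a reduced path of at most $R$
special edges that joins the ends of an edge of $Y_m$. For an edge $(z_mv,s)$
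with $v$ and $s$ fixed, this is a finite Boolean combination of the statements
in Lemma~\ref{local}. It follows that the label of the initial segment of
$\gamma_m$ of length $t+1$ (or of all of $\gamma_m$, if it is shorter) is the
same for all large $m$. By Lemma~\ref{local}(b), so is the set of times at which
$\gamma_m$ visits $C_m$. Hence either $r_m\in C_m$ for all large $m$, or for
all large $m$ there is an edge following the last visit, and its image in
$\Omega_n$ does not depend on $m$. This proves the claim.
\medskip

{\bf Step 3. A minimal system of subtrees.}\ \ A {\em system} is a sequence
$\uu=(\uu_m)_{m\ge n}$ of nonempty subtrees $\uu_m\subseteq\tr_m$ such that
$\uu_{m+1}$ maps into $\uu_m$. Like towers, systems may be specified from some
level on. Let $|\uu_m|$ be the union of the vertices of $\uu_m$, regarded as
subgraphs of $\wY_m$. These unions are connected and form a tower $|\uu|$. We
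call $\uu$ thin or thick according as $|\uu|$ is. The system $\tr$ is thick,
since $|\tr|=\wY$.

Let us find {\em a thick system $\uu$ all of whose proper subsystems are thin}.
Start with $\uu^0=\tr$ and $n_1=n$. Given $\uu^{j-1}$ and $n_j$, choose a thick
subsystem $\uu^j$ of $\uu^{j-1}$ for which the total number of vertices of the
trees $\uu^j_m$, $n\le m\le n_j$, is least. Every thick subsystem of $\uu^j$
then agrees with $\uu^j$ up to level $n_j$. Next choose $n_{j+1}>n_j$ so that
the graph $|\uu^j_{n_{j+1}}|$ has more vertices than $|\uu^j_{n_j}|$.

Let $\uu$ be the levelwise intersection of the systems $\uu^j$. It agrees with
$\uu^j$ up to level $n_j$, so it has no proper thick subsystem. Suppose that
$\uu$ is thin. By Lemma~\ref{lift}(b), for large $j$ the graph
$|\uu_{n_{j+1}}|$ maps isomorphically onto $|\uu_{n_j}|=|\uu^j_{n_j}|$. By
Lemma~\ref{lift}(a), it then contains $|\uu^j_{n_{j+1}}|$. This contradicts the
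choice of $n_{j+1}$. Thus $\uu$ is thick.

Replacing the trees $\uu_k$, $k\le m$, by the images of $\uu_{m+1}$ gives a
thick subsystem. Hence all the maps $\uu_{m+1}\to\uu_m$ are onto, and every edge
of $\uu_m$ lies on a thread of edges of $\uu$.
\medskip

{\bf Step 4. The contradiction.}\ \ Let $E$ be the set of threads of edges of
$\uu$. It is an inverse limit of finite sets, so it is a compact metrizable
space. It is nonempty: otherwise each $\uu_m$ is a single vertex, and $\uu$ is
thin by $(*)$. For each $k$ and each of the two types, the threads that have
this type at all levels $m\ge k$ form a closed subset of $E$. These subsets
cover $E$ by Step 2. By Baire's theorem, one of them has nonempty interior.
Hence there are a level $k$ and an edge $C$ of $\uu_k$ such that all edges over
$C$ in all the trees $\uu_m$, $m\ge k$, have the same type. We may assume that
this type is $A$, since the remaining argument is symmetric in $A$ and $B$.

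Deleting $C$ splits $\uu_k$ into two subtrees. Let $\vv_k$ be the one that
contains the $A$-vertex of $C$, and let $\ww_k$ be the other. For $m\ge k$,
the only edges of $\uu_m$ between a vertex over $\vv_k$ and a vertex over
$\ww_k$ are the edges over $C$. Each of them points to its end over $\vv_k$. So
a directed path in $\uu_m$ that starts over $\vv_k$ remains over $\vv_k$. All
maximal directed paths in $\uu_m$ end at the same vertex, the one nearest to the
root of $\tr_m$. Therefore the preimage $\vv_m$ of $\vv_k$ in $\uu_m$ is
connected.

The trees $\vv_m$ form a proper subsystem of $\uu$, which must be thin. So the
graphs $|\vv_m|$ have a bounded number of vertices. The edges of $\uu_m$ over
$C$ are pairwise disjoint nonempty subgraphs of $|\vv_m|$. Hence their number
is bounded too. Deleting them cuts $\uu_m$ into a bounded number of subtrees,
which we call pieces. Each piece of level $m+1$ maps into a piece of level $m$,
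and there are only finitely many threads of pieces. Each of these threads is a
proper subsystem of $\uu$, and so it is thin. By K\"onig's lemma, every thread
of $|\uu|$ is a thread of the tower of one of these finitely many subsystems.
Thus $\uu$ is thin, a contradiction.
\end{pf}

\begin{lm}
\label{thin}
Every tower is thin.
\end{lm}

\begin{pf}
Put $\rho=D+R+1$. Let $b$ be an integer that bounds the number of vertices in
any ball of radius $\rho$ in $\Gamma(S)$. Suppose that $Y^0$ is a thick tower.
Using Lemma~\ref{squeeze} repeatedly, we find thick towers $Y^1,\ldots,Y^b$ and
levels $n_1<\cdots<n_{b+1}$ such that, for $1\le j\le b$,
\begin{itemize}
\item each vertex of $Y^j_m$ is within distance $R$ of $Y^{j-1}_m$, for all $m$;
\item any two vertices of $Y^j_{n_j}$ are at distance at most $D$;
\item $Y^j_{n_{j+1}}$ has more vertices than $Y^j_{n_j}$.
\end{itemize}
The choices are made in the order $n_1,Y^1,n_2,Y^2,\ldots$.

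Take $m\ge n_{b+1}$ so large that $Y^b_m$ has vertices $v,v'$ at tree distance
greater than $2R^2b$. Both are within tree distance $R^2b$ of the hull of
$Y^j_m$, for every $j$. So the vertex $z$ of the tree geodesic from $v$ to $v'$
at tree distance $R^2b$ from $v$ lies in all these hulls. In particular, for
each $j$ there is a vertex $y^j$ of $Y^j_m$ within distance $R$ of $z$.

Let $\beta_j$ be the number of vertices in the ball of radius $\rho$ about
$p_{n_j}(z)$. A covering maps balls onto balls, so $\beta_j\le\beta_{j+1}$.
Suppose that $\beta_j=\beta_{j+1}$ for some $j\le b$. Then $p_{n_j}$ is injective
on the ball of radius $\rho$ about $p_{n_{j+1}}(z)$. The graph $Y^j_{n_j}$ lies
within distance $\rho-1$ of $p_{n_j}(z)$. Hence it lifts isomorphically to a
subgraph $Q'$ of that ball, and $Q'$ contains $p_{n_{j+1}}(y^j)$. By
Lemma~\ref{lift}(a), we have $Y^j_{n_{j+1}}\subseteq Q'$. This contradicts the
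third condition above. Therefore $1\le\beta_1<\cdots<\beta_{b+1}\le b$, which is
impossible.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{stab}]
Choose finitely many words in $S^{\pm1}$ that generate $L_0$. Inductively,
choose finitely many words that generate $L_{m+1}$ and are concatenations of
the words chosen for $L_m$ and their inverses. The words chosen for $L_m$ label
closed paths at $o_m$. Let $Y_m$ be the union of these paths and the vertex
$o_m$. Then $Y$ is a tower. By Lemmas~\ref{thin} and~\ref{lift}(b), there is
$n$ such that $p_n\colon Y_m\to Y_n$ is an isomorphism for all $m\ge n$. So the
words chosen for $L_n$ label closed paths at $o_m$, that is, $L_n\le G(c_m)$.
For $m<n$ this inclusion holds by hypothesis.
\end{pf}

\section{Proof of the dichotomy theorem}
\label{s3}

An {\em orbital} of a subgroup of $F$ is a component of the set of points moved
by the subgroup. A finitely generated subgroup has finitely many orbitals. An
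element {\em approaches} an end of an orbital if it moves points of the orbital
arbitrarily close to that end. Brin's ubiquity theorem \cite[Theorem 1]{Br99}
says that {\em if some element of a group $H\le F$ approaches one end of an
orbital of $H$ but not the other, then $H$ contains a copy of $F$}.

Notice also that if a group $H\le F$ fixes a point, then each element of
$[H,H]$ is identical near this point. Indeed, the one-sided slopes at the point
are homomorphisms from $H$ to an abelian group. For $J\subseteq[0,1]$ we write
$JH$ for the union of the sets $Jh$, $h\in H$.

\begin{pf}[Proof of Theorem~\ref{dich}]
Suppose that a subgroup of $F$ is not elementary amenable and contains no copy
of $F$. If a group is not elementary amenable, then the same is true of its
derived subgroup and of one of its finitely generated subgroups. So we obtain
nontrivial finitely generated subgroups
$$
G=L_0\ge L_1\ge\cdots,\qquad L_{m+1}\le[L_m,L_m],
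$$
where $G$ contains no copy of $F$. Each orbital of $L_{m+1}$ lies in an orbital
of $L_m$. By K\"onig's lemma, there are orbitals $J_m$ of $L_m$ with
$J_0\supseteq J_1\supseteq\cdots$. The generators of $L_{m+1}$ are identical
near the ends of $J_m$. Hence the closure of $J_{m+1}$ lies in $J_m$. All these
conditions are preserved when we pass to a subsequence that retains $L_0$.
\medskip

{\bf Step 1.}\ \ {\em After passing to a subsequence, there are groups $P_j$ and
open intervals $V_j$ such that $L_j\ge P_j\ge L_{j+1}$ and $J_mP_j=V_j$ for all
$m>j$.} (A related reduction for closed subgroups of $F$ appears
in~\cite{Gol}.)

Fix $j$. For $m>j$, the sets $U_m=J_mL_j$ are open, $L_j$-invariant and
decreasing. Call a standard interval {\em rich} if it contains infinitely many
points of one $L_j$-orbit. By Lemma~\ref{forest}(d), applied to $L_j$, there is
$n>j$ such that every rich interval contained in $U_n$ is contained in all the
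sets $U_m$.

Let $m\ge n$, let $V$ be the component of $U_m$ containing $J_m$, and let $P$ be
the stabilizer of $V$ in $L_j$. Then $L_m\le P$ and $V=J_mP$. So $P$ has no
fixed point in $V$, and every $P$-orbit in $V$ accumulates at both ends of $V$.
Thus each end of $V$ belongs to arbitrarily short rich intervals. If an end of
$V$ belonged to $U_n$, it would therefore belong to $U_m$. This is impossible,
since $V$ is a component of the open set $U_m$.

It follows that $V$ is the component of $U_n$ containing $J_n$. So $V$ and $P$
do not depend on $m\ge n$, and $L_n\le P$. We take $V_j=V$, $P_j=P$, and let $n$
be the index that follows $j$ in the subsequence.
\medskip

Let $N$ be the set of all elements of $G$ that are identical on $J_m$ for some
$m$, and hence for all large $m$.
\medskip

{\bf Step 2.}\ \ {\em Let $N_0\subseteq N$ and $Q=\langle P_j,N_0\rangle$. Then
$V_jQ$ is an open interval $(c,d)$, it is an orbital of $Q$, and
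$N_0\subseteq G(c)$.}

Each element of $P_j\cup N_0^{\pm1}$ maps $V_j$ onto an interval that meets
$V_j$. So $V_jQ$ is an open interval $(c,d)$, and $Q$ fixes its ends. By Step 1,
$$
(c,d)=J_mQ\qquad\mbox{for all }m>j.
$$
Since $L_m\le Q$ moves every point of $J_m$, the interval $(c,d)$ is an orbital
of $Q$.

Let $r\in N_0$ be identical on $J_m$, where $m>j$. Suppose that $r\notin G(c)$.
Then $\langle r\rangle$ has an orbital $(c,e)$, and $e<d$ because $r$ fixes the
points of $J_m$. Choose $k\in Q$ with $e\in J_mk$. The element $r^k$ is
identical near $e$. It fixes $c$ and has the same right slope at $c$ as $r$. So
$(c,e)$ is an orbital of $\langle r,r^k\rangle$, and $r^k$ approaches $c$ but
not $e$. By the ubiquity theorem, $G$ contains a copy of $F$, a contradiction.
\medskip

Now put $Q_j=\langle P_j,N\rangle$ and $(c_j,d_j)=V_jQ_j$. The groups $Q_j$ and
the intervals $V_j$ decrease, so $c_0\le c_1\le\cdots$. By Step 2, we have
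$N\subseteq G(c_j)$ for all $j$.
\medskip

{\bf Step 3.}\ \ {\em $G(c_{j+1})\le G(c_j)$ for all $j$.}

Let $g\in G$ be identical on $(c_{j+1},c_{j+1}+\ve)$. The right end of
$J_{j+3}$ lies in $J_{j+2}$, and hence in the orbital $(c_{j+1},d_{j+1})$ of
$Q_{j+1}$. So some $k\in Q_{j+1}$ maps $J_{j+3}$ into
$(c_{j+1},c_{j+1}+\ve)$. Then $kgk^{-1}\in N\subseteq G(c_j)$. Since $k$
belongs to $Q_j$, it fixes $c_j$. Hence $g\in G(c_j)$.
\medskip

{\bf Step 4.}\ \ {\em $L_j$ is not contained in $G(c_j)$.}

Otherwise the finitely generated group $L_j$ is identical on some interval
$(c_j,c_j+\ve)$, and so is $P_j$. Choose a finite set $N_0\subseteq N$ such that
the left end $c$ of $V_j\langle P_j,N_0\rangle$ is less than $c_j+\ve$. By Step
2, we have $N_0\subseteq G(c)$. So the whole group $\langle P_j,N_0\rangle$ is
identical on a right neighbourhood of $c$. But $c$ is the left end of one of
its orbitals, a contradiction.
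\medskip

Since $P_j$ fixes $c_j$, we have $L_{j+2}\le[P_j,P_j]\le G(c_j)$. By Step 3,
Theorem~\ref{stab} applies to the points $c_j$ and the groups $L_{j+2}$. It
gives $n$ such that $L_{n+2}\le G(c_m)$ for all $m$. For $m=n+2$ this
contradicts Step 4.
\end{pf}

\section{Proofs of the embedding and rigidity theorems}
\label{s4}

We first recall the universal diagram group. Let $\Phi$ be the set of all
increasing piecewise linear homeomorphisms of $[0,1]$ onto subintervals of
$[0,1]$ with dyadic ends, which have finitely many breakpoints, all dyadic, and
slopes integer powers of $2$. Let $O(\varphi)$ be the interior of the image of
$\varphi\in\Phi$. Let $\aaa$ be the partially commutative group with generators
$\alpha_\varphi$, $\varphi\in\Phi$, in which two different generators
$\alpha_\varphi$, $\alpha_{\varphi'}$ commute exactly when
$O(\varphi)\cap O(\varphi')=\emptyset$. The group $F$ acts on $\aaa$ by
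$\alpha_\varphi^f=\alpha_{\varphi f}$. Guba and Sapir~\cite{GS06a,GS06b} proved
that {\em the group $\gr=\aaa\rtimes F$ contains every countable diagram group
and has a total order invariant under multiplication on both sides}. Let
$\pi\colon\gr\to F$ be the projection.

We also need some facts about partially commutative groups. They hold for
$\aaa$ because it is a directed union of finitely generated partially
commutative retracts. By Baudisch's theorem~\cite{Bau}, two non-commuting
elements generate a free group of rank 2. For $a\in\aaa$, let $\supp a$ be the
set of generators that occur in a cyclically reduced conjugate of $a$. It
depends only on the conjugacy class of $a$. An element $b\ne1$ is {\em pure} if
it is not a proper power and $\supp b$ cannot be split into two nonempty sets
that commute with each other. The centralizer theorem of Servatius~\cite{Ser}
gives the following.
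\begin{enumerate}
\item[(i)] Every $a\ne1$ can be written, uniquely up to the order of factors, as
$b_1^{k_1}\cdots b_t^{k_t}$, where $k_i>0$ and the $b_i$ are commuting pure
elements with pairwise disjoint supports. Every element that commutes with $a$
commutes with these {\em pure factors} $b_i$.
\item[(ii)] If pure elements $b$, $b'$ commute, then either $b'=b^{\pm1}$, or
their supports are disjoint and commute with each other.
\end{enumerate}

Finally, let $X$ be the Cayley graph of $\aaa$, with edges joining $a$ to
$\alpha_\varphi a$. It is the 1-skeleton of a CAT(0) cube complex, and all
edges dual to one hyperplane have the same label. The group $\gr$ acts on this
complex, $\aaa$ by right multiplication and $F$ by conjugation. Every $b\ne1$ in
$\aaa$ has an {\em axis}, that is, a bi-infinite geodesic of $X$ along which
$b$ translates. We orient it in the direction of translation. The labels of its
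edges form the set $\supp b$.

All axes of $b$ cross the same hyperplanes in the same directions. To see this,
fix a transversely oriented hyperplane $W$, and count with signs the crossings
of the hyperplanes in its $\langle b\rangle$-orbit by a path from a vertex $v$
to $vb$. The result does not depend on the path or on $v$. If $v$ lies on an
axis, the result is positive, negative or zero according as this axis crosses
$W$ positively, negatively or not at all.

\begin{pf}[Proof of Theorem~\ref{emb}]
Let $H$ be a countable subgroup of a diagram group, without non-abelian free
subgroups. Its diagrams involve only countably many letters and relations, so
we may assume that $H\le\gr$. The group $A=H\cap\aaa$ is abelian by Baudisch's
theorem. Let $\Lambda$ consist of the pure factors of the nontrivial elements of
$A$ and of their inverses. By (i), this set is invariant under conjugation by
$H$, and its elements commute with each other.

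For $b\in\Lambda$, let $O(b)$ be the union of the intervals $O(\varphi)$ with
$\alpha_\varphi\in\supp b$. Then $O(b^h)=O(b)\pi(h)$ for $h\in H$. By (ii), the
sets $O(b)$ and $O(b')$ are disjoint unless $b'=b^{\pm1}$.

Since $\gr$ is totally ordered, no $b\in\Lambda$ is conjugate to its inverse.
If $b^h=b$, then $\pi(h)$ permutes the finite set $\supp b$. A positive power of
$\pi(h)$ then fixes each element of this set, and so it is identical on $O(b)$.
Being increasing, $\pi(h)$ itself is identical on $O(b)$. Therefore, starting
from representatives of the $H$-orbits of the pairs $\{b,b^{-1}\}$, we can
choose nontrivial elements $f_b\in F$, $b\in\Lambda$, such that $f_b$ moves only
points of $O(b)$ and
$$
f_{b^{-1}}=f_b^{-1},\qquad f_{b^h}=f_b^{\pi(h)}\quad(h\in H).
$$
These elements commute with each other.

Let $e$ be an oriented edge of $X$. There is at most one $b\in\Lambda$ whose
axes cross the hyperplane dual to $e$ in the direction of $e$. Indeed, the label
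of $e$ determines the pair $\{b,b^{-1}\}$, and a geodesic crosses a hyperplane
at most once. Put $\omega(e)=f_b$ if such $b$ exists, and $\omega(e)=1$
otherwise. The value $\omega(e)$ depends only on the oriented hyperplane, and
$\omega(e^{-1})=\omega(e)^{-1}$. Hence the product of the values of $\omega$
along a path depends only on its ends $v,v'$. Denote it by $\omega(v,v')$. By
construction,
$$
\omega(vh,v'h)=\omega(v,v')^{\pi(h)}\qquad(h\in H).
$$
Fix a vertex $o$, and put $\delta(h)=\omega(o,oh)$. Then
$\delta(gh)=\delta(g)^{\pi(h)}\delta(h)$. Thus $\psi(h)=\pi(h)\delta(h)$
defines a homomorphism $\psi\colon H\to F$.

Let us check that $\psi$ is injective on $A$. The abelian group
$\langle\Lambda\rangle$ permutes the axes of each $b\in\Lambda$, so it preserves
$\omega$. It follows that $a\mapsto\omega(v,va)$ is a homomorphism on
$\langle\Lambda\rangle$ which does not depend on $v$. Taking $v$ on an axis of
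$b\in\Lambda$, we see that it sends $b$ to $f_b^{\ell(b)}$, where $\ell(b)>0$ is
the translation length. If $1\ne a\in A$ is written as in (i), then
$$
\psi(a)=\delta(a)=f_{b_1}^{k_1\ell(b_1)}\cdots f_{b_t}^{k_t\ell(b_t)}\ne1,
$$
because the factors are nontrivial and move disjoint sets of points.

Since $A$ is the kernel of $\pi$ on $H$, the map $h\mapsto(\pi(h),\psi(h))$
embeds $H$ into $F\times F$. The latter group is isomorphic to the stabilizer
of $1/2$ in $F$.
\end{pf}

\begin{pf}[Proofs of Theorems~\ref{tits} and~\ref{rigid}]
Neither $F$ nor a non-abelian free group is elementary amenable. Conversely,
suppose that a subgroup $H$ of a diagram group is not elementary amenable and
has no non-abelian free subgroups. Some finitely generated subgroup of $H$ is
not elementary amenable. It embeds into $F$ by Theorem~\ref{emb}, so it contains
a copy of $F$ by Theorem~\ref{dich}. This proves Theorem~\ref{tits} and the
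implication $1\Longrightarrow2$ of Theorem~\ref{rigid}. For
$2\Longrightarrow1$, take the copy of $F$ itself. Conditions 2 and 3 are
equivalent by~\cite{GS02}.
\end{pf}

\begin{rk}
{\rm
Elementary amenability cannot be replaced by virtual solvability in
Theorem~\ref{rigid}. Put $W_1=\zz$ and $W_{n+1}=W_n\mathbin{\rm wr}\zz$. The
restricted direct product of all the groups $W_n$ is a diagram group
\cite{GS99,GS06b}. It is elementary amenable, so it contains neither $F$ nor a
non-abelian free group. But it is not virtually solvable.
}
\end{rk}

\begin{rk}
{\rm
In~\cite{BBM} the Brin--Sapir conjecture is stated for the group of all
increasing piecewise linear homeomorphisms of $[0,1]$. We do not prove it in
that generality. Lemma~\ref{forest} relies on the description of elements of $F$
by replacements of prefixes, and we have no substitute for it when slopes and
breakpoints are arbitrary.
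}
\end{rk}

\end{document}
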